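\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\title{Stable hopfions in a homogeneous chiral magnetic film}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study a homogeneous chiral magnetic film of finite thickness and infinite lateral extent.
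Its three-dimensional energy contains exchange, an in-plane Dzyaloshinskii--Moriya interaction,
Zeeman energy, uniaxial anisotropy, and a perpendicular anisotropy on the two surfaces.
For thick films with coefficients near the critical coupling, we show that this energy has a smooth, localized local minimizer with Hopf invariant one.
It is stable against all small $H^1$ perturbations, including nonsymmetric and singular ones.
Such hopfions have been found in simulations since 2018, but existence proofs have relied on higher-order terms in the energy.
Our starting point is that every horizontal slice of the Hopf map solves the Bogomol'nyi equation of the planar chiral magnet.
A calibration by a weighted Jacobian computes the logarithmically divergent energy in the tails of the slices,
and this energy keeps the hopfion from shrinking.
\end{abstract}
\tableofcontents

\section{Introduction}

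A magnetic hopfion is a localized three-dimensional pattern in which the preimages of two generic directions of the magnetization are linked closed curves.
Derrick's scaling argument~\cite{Der64} rules out such patterns when the energy consists of exchange and a nonnegative potential.
Bogdanov~\cite{Bog95} proposed that the Dzyaloshinskii--Moriya interaction (DMI), which stabilizes planar skyrmions~\cite{BY89}, can do the same in three dimensions.
In 2018, Sutcliffe~\cite{Sut18}, Tai and Smalyukh~\cite{TS18}, and Liu, Lake and Zang~\cite{LLZ18}
found hopfions numerically in chiral magnets confined between two surfaces with perpendicular anisotropy.
Hopfions have since been reported in experiments~\cite{Ken21,Zhe23}; see~\cite{LS26,KK26} for recent simulations.

We work with the film $\Omega=\R^2\times(-\ell,\ell)$. Writing $m=(m',m_3)$ and $\nabla'=(\partial_1,\partial_2)$, its energy is
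\begin{equation}\label{energy}
E(m)=\int_\Omega\Big(\frac12|\nabla m|^2-2\kappa\,m'\cdot\nabla'm_3+h(1-m_3)+K(1-m_3^2)\Big)
+K_s\int_{\partial\Omega}(1-m_3^2).
\end{equation}
All coefficients are constant, and $m$ ranges over
\[
\mathcal A=\{m\colon\Omega\to\Sp:\ m-e_3\in H^1(\Omega;\R^3)\}.
\]
The DMI in \eqref{energy} is that of polar crystals.
A fixed rotation or reflection of $m'$ turns it into the in-plane part of the bulk DMI, or into the DMI of the class $D_{2d}$, so our result covers these too.

Suppose that $m$ is continuous on $\overline\Omega$, tends to $e_3$ at infinity, and has $m_3>0$ on $\partial\Omega$.
Extend it continuously to $\R^3\cup\{\infty\}$ with $m_3>0$ outside $\Omega$.
The extension is unique up to homotopy, and its class $H(m)\in\pi_3(\Sp)=\mathbb Z$ is the Hopf invariant of $m$.

The planar theory of a single skyrmion is now well developed.
Melcher~\cite{Mel14} proved that minimizers of degree $-1$ exist.
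Duan~\cite{Dua26} showed by a calibration that they are unique up to translation and axially symmetric for the Zeeman potential.
Di Fratta, Muratov, Simon and Slastikov~\cite{DMSS26} did so for easy-axis anisotropy, and Li~\cite{Li26} treated combinations of the two potentials.
These results use that the degree is continuous in the energy space and bounds the exchange energy from below.
The Hopf invariant has neither property.
A compactly supported texture shrunk by a factor $s$ has energy $O(s)$, so minimizing in a Hopf class does not produce a hopfion.
Moreover, local minimizers in three dimensions may have point singularities.
Existence theorems are available when a higher-order term removes these obstacles:
see Lin and Yang~\cite{LY04} for the Faddeev model, and Bacho and Melcher~\cite{BM26} for frustrated magnets.
We know of no existence theorem for hopfions stabilized by the DMI in a continuous medium.

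Our result provides one. We fix the unit of length by $\kappa=2$ and describe the other four coefficients by
\begin{equation}\label{parameters}
\ell=\frac1\eps,\qquad h=4+(\alpha-\beta)\eps^2,\qquad K=-2+\frac{\beta\eps^2}2,\qquad K_s=\frac{k\eps}2 .
\end{equation}
The limit $h=\kappa^2$, $K=-\kappa^2/2$ is the critical coupling of~\cite{DM17,BRS20,IMRS25}.
The number $k=2K_s\ell$ is the dimensionless strength of the surface anisotropy.

\begin{theorem}[Existence of stable hopfions]\label{main}
Let $\alpha\ge0$ and $0<\eta<1$. For every sufficiently large $k$ there are numbers $0<\beta_0<\beta_*$ and $C$ with the following property.
If $\beta_0<\beta<\beta_*$ and $\eps>0$ is sufficiently small, depending on $\alpha,\eta,k,\beta$,
then there is $m\in\mathcal A$ such that:
\begin{enumerate}
\item[(i)] $m$ is smooth in $\Omega$, is continuous on $\overline\Omega$, and tends to $e_3$ at infinity.
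Moreover, $|m-e_3|<\eta$ on $\partial\Omega$ and $H(m)=1$.
\item[(ii)] $m$ is a local minimizer of $E$ in $\mathcal A$ for the $H^1$ topology.
Along every continuous path in $\mathcal A$ that starts at $m$ and satisfies $E\le E(m)+2\eps$, one has $E\ge E(m)$.
\item[(iii)] $E(m)=8\pi(\alpha+k)\,\eps\log(1/\eps)+O(\eps)$ as $\eps\to0$.
The set $\{m_3\le0\}$ lies within distance $C$ of a vertical circular cylinder whose radius $R$ satisfies $C^{-1}\le(\beta_*-\beta)R\le C$.
\end{enumerate}
\end{theorem}

The competitors in (ii) need not be symmetric or continuous.
Since $E(m)>0=E(e_3)$, the hopfion is metastable, and an energy barrier of at least $2\eps$ separates it from the uniform state.
The reflection $x_3\mapsto-x_3$ gives a hopfion with $H=-1$.
The DMI cannot be dropped: without it, and with the same potential, a horizontal contraction lowers the energy of every $m\ne e_3$.

The theorem concerns an asymptotic range of parameters.
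It does not include the nonlocal stray field, or the vertical derivative in the DMI of cubic crystals, which appears in the simulations~\cite{Sut18,TS18,LLZ18}.
We also do not prove that $m$ is unique or exactly axially symmetric.

\paragraph{Strategy and new ingredients.}
Put $z=x_1+ix_2$, and let $v$ be the stereographic coordinate with $v=\infty$ at $e_3$.
At the critical coupling, the planar energy has a Bogomol'nyi bound~\cite{DM17}.
Barton-Singer, Ross and Schroers~\cite{BRS20} found that the bound is attained when $v-\bar z$ is meromorphic.
Now the Hopf map $\R^3\to\Sp$ can be written as
\begin{equation}\label{hopf}
v=\frac{|z|^2+(\zeta+i)^2}{z}=\bar z-\frac{(1-i\zeta)^2}{z},\qquad (z,\zeta)\in\C\times\R .
\end{equation}
Indeed, $v=2Z_2/Z_1$, where $(Z_1,Z_2)=(2z,\,|z|^2+\zeta^2-1+2i\zeta)/(1+|z|^2+\zeta^2)$ is the inverse stereographic projection onto $\mathbb S^3$.
Hence every horizontal slice of the Hopf map is a Bogomol'nyi solution of degree zero, and it has zero planar energy.
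In a thick film we can therefore look for a hopfion as a slowly traversed path in the space $\cM$ of such solutions,
in the spirit of Manton's approximation~\cite{Man82}.

The slices of our paths are rings of large radius $R$.
To leading order their energy is $R$ times a line tension, and $\beta_*$ is the value at which this tension vanishes.
The picture of a hopfion as a closed planar texture comes from the physics literature; see~\cite{Sut18,LS26}.
A positive tension alone would shrink the ring.
However, every slice has a tail $|m-e_3|\sim2/|z|$ between the radii $R$ and $1/\eps$,
whose energy is proportional to $\log(1/(\eps R))$ and decreases with $R$.
The competition between these two terms selects the radius.

The main difficulty is that the tail energy diverges as $\eps\to0$, while the radius is decided by its bounded part.
We need a lower bound with the exact logarithmic coefficient, valid for all nearby maps.
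We obtain it from a weighted Jacobian, the tool used in~\cite{Dua26,DMSS26}, with two modifications.
First, our slices have degree zero, so their weighted Jacobian integrates to zero; we use only its negative part.
Second, the surface anisotropy acts on just two slices, so we first spread it over a boundary layer whose thickness depends on $|m-e_3|$.
Local minimizers then come from a constrained problem whose constraint is inactive, as in Kohn and Sternberg~\cite{KS89}.
Their vertical derivative is small, and this excludes singularities.

\paragraph{Outline.}
Section~\ref{sec:planar} describes $\cM$ and the planar maps near it.
Section~\ref{sec:reduced} analyses the energy of paths in $\cM$.
Section~\ref{sec:calibration} contains the calibration, and Section~\ref{sec:limit} the constrained minimization and its limit.
Theorem~\ref{main} is proved in Section~\ref{sec:proof}.

\section{Planar maps at the critical coupling}\label{sec:planar}

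Let $\cX$ be the set of maps $u\colon\R^2\to\Sp$ with $\nabla u\in L^2$ and $u-e_3\in L^4$.
Distances between planar maps are measured in $L^4(\R^2)$. We write
\[
v=\frac{u_1-iu_2}{1-u_3},\qquad
\omega=\frac14|u-e_3|^2=\frac{1-u_3}2=\frac1{1+|v|^2},\qquad
j=u\cdot(\partial_1u\times\partial_2u),
\]
so that $|\mathrm du|=2\omega|\mathrm dv|$.
The degree $Q(u)=\frac1{4\pi}\int j$ is an integer on $\cX$; see~\cite[Section~2.1]{IMRS25}. Put
\[
Z(u)=\int\omega^2,\qquad
W(u)=\int\Big(\frac12|\nabla u|^2-2|u-e_3|^2\,\nabla\cdot u'+8\omega^2\Big).
\]
Thus $W$ is the planar energy at the critical coupling, and
\begin{equation}\label{coercive}
W(u)\ge\frac14\|\nabla u\|_2^2-CZ(u).
\end{equation}

Let $N(u)=2(e_2\times u-e_1+u_1u)$ and $B(u)=\partial_1u+u\times\partial_2u+N(u)$.
A direct computation gives $|N|=4\omega$, $|B|=4\omega|\partial_{\bar z}v-1|$, and
\[
\tfrac12|B|^2=\tfrac12|\nabla u|^2-j+2\big((u_3-1)\nabla\cdot u'-u'\cdot\nabla u_3\big)+8\omega^2 .
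\]
An integration by parts yields the Bogomol'nyi identity of~\cite{DM17,BRS20},
\begin{equation}\label{bogo}
W(u)=4\pi Q(u)+\frac12\int|B(u)|^2 .
\end{equation}

Let $\cM\subset\cX$ be the set of smooth maps given by
\begin{equation}\label{moduli}
v=\bar y+\lambda y+b+\frac ay,\qquad y=z-p,\qquad a,b,p,\lambda\in\C,\quad a\ne0,\quad|\lambda|<1 .
\end{equation}
They decay like $1/|z|$, so none of them belongs to $e_3+L^2$.
The difference of two of them is in $L^2$ only if they have the same $\lambda$.

\begin{lemma}[Classification]\label{classification}
A map $u\in\cX$ satisfies $Q(u)=W(u)=0$ if and only if $u\in\cM\cup\{e_3\}$.
The parametrization \eqref{moduli} is a homeomorphism onto $\cM$.
\end{lemma}
\begin{proof}
Let $Q(u)=W(u)=0$, so that $B(u)=0$.
Then $\varphi=v-\bar z$ is a weakly holomorphic $H^1_{\rm loc}$ map into the Riemann sphere.
It is weakly harmonic, hence smooth~\cite{Hel02}.
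Either $\varphi\equiv\infty$, which means $u=e_3$, or $\varphi$ is meromorphic. Assume the latter.

\emph{Behavior at infinity.}
On the unit disc, the meromorphic function $z\mapsto v(z_0+z)-\bar z$ has spherical derivative at most $C|\nabla u(z_0+z)|$.
As $|z_0|\to\infty$, the spherical area of its image tends to zero, so these functions form a normal family~\cite[Theorem~6.1]{Hay64}.
They tend to $\infty$ in measure, hence locally uniformly. Thus $v\to\infty$ at infinity.

\emph{$\varphi$ is rational.}
We may assume that $0$ is not a pole. Put $g=z\varphi$.
On the circle $|z|=\rho$ we have $g+\rho^2=zv$, which has modulus at least $1$ for large $\rho$.
Hence the number of zeros of $g+\rho^2$ in $|z|<\rho$ is eventually independent of $\rho$.
For large $\rho$ these zeros avoid a fixed disc about the origin. By Jensen's formula,
\[
\fint_{|z|=\rho}\log|g+\rho^2|+\sum_{\text{poles }|z_i|<\rho}\log\frac\rho{|z_i|}=O(\log\rho).
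\]
Since $\log^+|g|\le\log|g+\rho^2|+\log(2\rho^2)$ on the circle, the Nevanlinna characteristic of $g$ is $O(\log\rho)$.
Therefore $g$ is rational~\cite{Hay64}.

\emph{The degree.}
We count the preimages of $e_3$ in $\C\cup\{\infty\}$.
A finite pole of $\varphi$ contributes its order.
If $\varphi=\lambda z+O(1)$ at infinity, then $|\lambda|\ne1$, because otherwise $v$ would stay bounded along a line.
The point at infinity contributes $-1$ if $|\lambda|<1$.
It contributes a positive number if $|\lambda|>1$ or if $\varphi$ grows faster than linearly.
So $Q(u)=0$ exactly when $v$ has the form \eqref{moduli}. This count also proves the converse.

\emph{The parametrization.}
It is continuous by dominated convergence.
If $u_n\to u$ in $\cM$, write $\varphi_n$ as the quotient of a quadratic and a linear polynomial, with a coefficient vector of norm one.
Every limit of these vectors represents $\varphi$.
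Since $\varphi$ has a finite pole, its representation is unique up to a factor, and the parameters converge.
\end{proof}

The functional $W$ is not weakly lower semicontinuous on $\cX$, because a skyrmion of energy $-4\pi$ can escape to infinity.
A small $L^4$ distance prevents this.

\begin{lemma}[Semicontinuity]\label{semicontinuity}
Let $u_n,u\in\cX$, with $u_n\to u$ almost everywhere, $\sup_n\|\nabla u_n\|_2<\infty$, and $\limsup\|u_n-u\|_4\le1/2$.
Put $Y_n=\frac12\|\nabla(u_n-u)\|_2^2$. Then
\begin{equation}\label{splitting}
W(u_n)-W(u)\ge Y_n-4\|u_n-u\|_4^2\sqrt{Y_n}-o(1),
\end{equation}
and $\liminf W(u_n)\ge W(u)$.
\end{lemma}
\begin{proof}
Put $f_n=u_n-u$. Both $\nabla f_n$ and $|f_n|^2$ tend to zero weakly in $L^2$, and so $f_n\cdot(u-e_3)\to0$ strongly in $L^2$.
Hence the exchange term changes by $Y_n+o(1)$, and the DMI term by $-2\int|f_n|^2\nabla\cdot f_n'+o(1)$.
Fatou's lemma for $Z$ now gives \eqref{splitting}.

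Along a subsequence with $Q(u_n)=Q(u)$, the last assertion follows from \eqref{bogo}, since $B(u_n)\rightharpoonup B(u)$.
The functionals $\frac12\int|\nabla u|^2\pm4\pi Q(u)=\frac12\int|\partial_1u\mp u\times\partial_2u|^2$ are likewise lower semicontinuous,
so $4\pi|Q(u_n)-Q(u)|\le Y_n+o(1)$.
Along a subsequence with $Q(u_n)\ne Q(u)$, we thus have $Y_n\ge4\pi-o(1)$, and \eqref{splitting} applies.
\end{proof}

In particular, if $u_n\in\cX$ converges in $L^4$ to $g\in\cM$, then
\begin{equation}\label{strong}
\|\nabla(u_n-g)\|_2^2\le3W(u_n)+o(1).
\end{equation}
This follows from \eqref{splitting} along subsequences with bounded gradients.
Along subsequences with $\|\nabla u_n\|_2\to\infty$, it holds because $W(u_n)=(\frac12+o(1))\|\nabla u_n\|_2^2$.

We will use the weighted degree formula~\cite[Lemma~6.1]{Dua26}: if $u-e_3\in H^1(\R^2)$, $|u|=1$, and $G\in C([0,1])$, then
\begin{equation}\label{weighted}
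\int G(\omega)\,j=4\pi Q(u)\int_0^1G .
\end{equation}
The next lemma says that a map near $\cM$ with small energy covers a cap around $e_3$ with negative orientation.
We write $j_-=\max(-j,0)$.

\begin{lemma}[Negative covering]\label{covering}
Let $\cK\subset\cM$ be compact. There are $\delta,\tau_*\in(0,1)$ such that every $u\in\cX$ with $\dist(u,\cK)\le\delta$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $W(u)\ge\delta$.
\item[(b)] $Q(u)=0$. If in addition $u-e_3\in L^2$, then $\int G(\omega)\,j_-\ge4\pi\int_0^{\tau_*}G$ for every nonnegative $G\in C_c(0,\tau_*)$.
\end{enumerate}
In both cases $W(u)\ge0$.
\end{lemma}
\begin{proof}
Otherwise there are $u_n\to g\in\cK$ in $L^4$ with $W(u_n)<1/n$, for which (b) fails with $\tau_*=1/n$.
By \eqref{strong}, $\nabla u_n\to\nabla g$ in $L^2$, so $Q(u_n)=0$ for large $n$.
By Fubini's theorem, along a subsequence $u_n\to g$ in $H^1(\partial D)$ for some disc $D$ centered at the pole $p$ of $g$.
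The coordinates $v$ of these maps are uniformly bounded on $\partial D$.
Define $\hat u_n$ and $\hat g$ by replacing $v$ inside $D$ with the harmonic extension of its trace.

The map $\hat g$ takes the value $e_3$ only at infinity, so $Q(\hat g)=-1$.
Since $\nabla\hat u_n\to\nabla\hat g$ in $L^2$, also $Q(\hat u_n)=-1$ for large $n$.
By the maximum principle, $\omega(\hat u_n)\ge\tau_1$ in $D$, for some $\tau_1>0$ independent of $n$.
If $G$ is supported in $(0,\tau_1)$ and $u_n-e_3\in L^2$, then \eqref{weighted} applied to $\hat u_n$ gives
\[
\int_{\R^2\setminus D}G(\omega(u_n))\,j(u_n)=-4\pi\int_0^1G .
\]
So (b) holds for large $n$, a contradiction. The last assertion follows from \eqref{bogo}.
\end{proof}

\section{The reduced energy}\label{sec:reduced}

Put $\Sigma=\R^2\times(-1,1)$ and $u(z,\zeta)=m(z,\zeta/\eps)$.
We write $u(\zeta)$ for a slice and $\dot u=\partial_\zeta u$.
With the coefficients \eqref{parameters}, $E(m)=2\eps F_\eps(u)$, where
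\begin{equation}\label{Feps}
F_\eps(u)=\frac1{2\eps^2}\int_{-1}^1W(u(\zeta))\dd\zeta
+\int_\Sigma\Big(\frac14|\dot u|^2+\alpha\omega-\beta\omega^2\Big)+k\int_{\partial\Sigma}(\omega-\omega^2).
\end{equation}
Throughout, we set
\[
\Lambda=2(\alpha+k),\qquad c_1=2/\eta,\qquad\jb s=\sqrt{1+s^2}.
\]
Constants $C,C_0,C_1,\dots$ depend only on $\alpha,\eta,k$. Constants $C'$ may also depend on $\beta$.

On $\cM$ the first term of \eqref{Feps} vanishes, but $\int\omega$ is infinite. For $\lambda=0$ we define its finite part
\[
M(u)=\lim_{\rho\to\infty}\Big(\int_{|z|<\rho}\omega-2\pi\log\rho\Big).
\]
Since $\omega=|\bar z+\lambda z|^{-2}(1+O(1/|z|))$ at infinity, we have as $\tau\to0$, locally uniformly in the parameters,
\begin{equation}\label{truncated}
\int(\omega-\tau)_+=
\begin{cases}
\dfrac{\pi}{1-|\lambda|^2}\log\dfrac1\tau+O(1)&\text{on }\cM,\\[2ex]
\pi\log\dfrac1\tau+M(u)-\pi+o(1)&\text{if }\lambda=0.
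\end{cases}
\end{equation}

For $a\notin[0,\infty)$ write $a=-(R-ic/2)^2$ with $R>0$ and $c\in\R$.
A \emph{path} is an $H^1$ function $P=(c,R,b,p)$ on $[-1,1]$ with $R>0$.
It defines slices $u(\zeta)\in\cM$ with $\lambda=0$, and its reduced energy is
\[
\cF(P)=\int_{-1}^1\Big(\frac14\|\dot u\|_2^2+\alpha M(u)-\beta Z(u)\Big)\dd\zeta+k\sum_\pm(M-Z)(u(\pm1)).
\]
The Hopf map \eqref{hopf} corresponds to $P=(2\zeta,1,0,0)$.

For large $R$, the energy per unit length of the ring is governed by
\[
T_\beta(c)=\int_{-1}^1\Big(\frac{\dot c^2-\beta}{\jb c^3}+\frac{2\alpha}{\jb c}\Big)\dd\zeta
+k\sum_\pm\Big(\frac2{\jb{c(\pm1)}}-\frac1{\jb{c(\pm1)}^3}\Big).
\]
Call $c\in H^1(-1,1)$ \emph{admissible} if $\pm c(\pm1)\ge c_1$.
The line tension $\gamma(\beta)$ is the infimum of $T_\beta$ over admissible functions.

\begin{lemma}[The line tension]\label{tension}
If $k$ is large, depending on $\alpha$ and $\eta$, there are $\beta_*>\delta_1>0$ and $C_1$ such that the following holds for $\beta_*-\delta_1<\beta<\beta_*$.
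The infimum $\gamma(\beta)$ is attained, and
\[
C^{-1}(\beta_*-\beta)\le\gamma(\beta)\le2(\beta_*-\beta).
\]
Every admissible $c$ with $T_\beta(c)\le\gamma(\beta)+\delta_1$ satisfies
\begin{equation}\label{margin}
|c|\le C_1-2,\qquad\pm c(\pm1)\ge c_1+2 .
\end{equation}
\end{lemma}
\begin{proof}
The variable $\phi=\int_0^c\jb s^{-3/2}\dd s$ ranges over a bounded interval $(-\phi_\infty,\phi_\infty)$,
and $\phi_\infty-|\phi|\sim2|c|^{-1/2}$ as $|c|\to\infty$. In this variable,
\[
T_\beta=\int_{-1}^1\big(\dot\phi^2+U(\phi)\big)\dd\zeta+k\sum_\pm S(\phi(\pm1)),
\]
where $U=2\alpha\jb c^{-1}-\beta\jb c^{-3}$ and $S=2\jb c^{-1}-\jb c^{-3}\ge\jb c^{-1}$.
Extend $U$ and $S$ by zero for $|\phi|\ge\phi_\infty$.
The extensions are $C^1$, and their derivatives are $O((\phi_\infty-|\phi|)_+)$.

Under the same endpoint constraints, the extended functional has a minimum $\tilde\gamma(\beta)$.
This function is concave and $2$-Lipschitz in $\beta$, and $\tilde\gamma(0)>0$.
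The test function $\phi=\phi_\infty\zeta$ shows that $\tilde\gamma(\beta_1)<0$ for some $\beta_1>0$ depending only on $\alpha$.
So $\tilde\gamma$ has a unique positive zero $\beta_*<\beta_1$, and it satisfies the two asserted bounds on $[0,\beta_*]$.

Let $\phi$ be a minimizer for $\beta_*$. Then $kS(\phi(\pm1))\le2\beta_1$.
For large $k$ this forces $\pm\phi(\pm1)$ to exceed the value that corresponds to $c=c_1+3$.
The constraints are therefore inactive, and
\[
2\ddot\phi=U'(\phi),\qquad\pm2\dot\phi(\pm1)+kS'(\phi(\pm1))=0 .
\]
Suppose that $\max|\phi|\ge\phi_\infty$. At a maximum point, $\dot\phi=0$; at an endpoint this follows from the boundary condition.
By Gronwall's lemma $\phi$ is constant, which contradicts the constraints. Hence $|\phi|<\phi_\infty$.

Finally, any sequence of almost minimizers with $\beta\to\beta_*$ has a subsequence that converges uniformly to a minimizer for $\beta_*$.
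This gives \eqref{margin} for suitable $\delta_1$ and $C_1$, and it shows that $\gamma=\tilde\gamma$ near $\beta_*$.
\end{proof}

For a path, set
\[
c_\theta=c+\operatorname{Im}(be^{i\theta}),\qquad
\xi_\theta=-2\dot R+i\dot c+(\dot b-\dot{\bar p})e^{i\theta}-\dot p\,e^{-i\theta}.
\]
Below, $\fint$ is the mean over $\theta\in(0,2\pi)$.
Note that $\operatorname{Im}\xi_\theta=\dot c_\theta$ and $\fint|\xi_\theta|^2\ge\frac13|\dot P|^2$.

\begin{lemma}[Large rings]\label{rings}
Uniformly for $|c|+|b|\le C_1$ and large $R$,
\begin{align*}
Z(u)&=\frac{\pi^2R}2\fint\jb{c_\theta}^{-3}+O(1),\\
M(u)&=\pi^2R\fint\jb{c_\theta}^{-1}-2\pi\log R+O(1),\\
\frac14\|\dot u\|_2^2&=\frac{\pi^2R}2\fint|\xi_\theta|^2\jb{c_\theta}^{-3}+O(|\dot P|^2).
\end{align*}
\end{lemma}
\begin{proof}
Write $R-ic/2=\varrho\sigma$ with $\varrho>0$ and $|\sigma|=1$, so that $\varrho=R+O(1/R)$ and $\sigma=1+O(1/R)$.
Put $y=\varrho qe^{i\theta}$ with $q>0$, and $t=\varrho(q-1/q)\in\R$.
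The area element is $\varrho q^3(1+q^2)^{-1}\dd t\dd\theta$, and
\[
e^{i\theta}v=t+\frac{ic\sigma}q+be^{i\theta},\qquad
e^{i\theta}\dot v=\frac\sigma q(-2\dot R+i\dot c)+(\dot b-\dot{\bar p})e^{i\theta}-\frac{\sigma^2}{q^2}\dot p\,e^{-i\theta}.
\]
Since $|t+ic\sigma/q|^2=t^2+c^2$, we have, for all values of the parameters,
\begin{equation}\label{modulus}
\Big||v|-\sqrt{t^2+c^2}\Big|\le|b| .
\end{equation}
Recall also that $\frac14|\dot u|^2=\omega^2|\dot v|^2$.

\emph{The region $|t|>R$.}
Here $\omega\le Ct^{-2}$, and the area element multiplied by $1+q^{-4}$ is at most $C|t|\dd t\dd\theta$.
So this region contributes $O(R^{-2})$ to $Z$ and $O(R^{-2}|\dot P|^2)$ to $\|\dot u\|_2^2$.
The part $t<-R$ has area $O(R^2)$ and contributes $O(1)$ to $M$.
For $t>R$ we have $\omega=|y|^{-2}(1+O(R^2|y|^{-2}+|y|^{-1}))$, so this part contributes $-2\pi\log R+O(1)$ to $M$.

\emph{The region $|t|\le R$.}
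The area element is $\frac12\big(\varrho+t+O(t^2/R)\big)\dd t\dd\theta$, and
\[
\omega=\omega_0\big(1+O(1/R)\big),\qquad e^{i\theta}\dot v=\xi_\theta+O(\jb t|\dot P|/R),
\]
where
\[
\omega_0=\big(1+|t+ic+be^{i\theta}|^2\big)^{-1}=\jb t^{-2}+O(\jb t^{-3}).
\]
Moreover,
\[
\int_\R\omega_0\dd t=\frac\pi{\jb{c_\theta}},\qquad\int_\R\omega_0^2\dd t=\frac\pi{2\jb{c_\theta}^3}.
\]
These integrals give the main terms. All other terms are bounded as stated.
In the formula for $M$, we use that the odd function $t\jb t^{-2}$ integrates to zero over $[-R,R]$.
\end{proof}

For a path with constant $R$, $b=p=0$, and $c$ minimizing $T_\beta$, the lemma gives
\[
\cF=\frac{\pi^2}2\gamma(\beta)R-2\pi\Lambda\log R+O(1).
\]
The explicit terms are minimal at
\[
\bar R=\frac{4\Lambda}{\pi\gamma(\beta)},
\]
which tends to infinity as $\beta\uparrow\beta_*$. We denote this path with $R=\bar R$ by $P_*$. Then
\begin{equation}\label{testpath}
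\cF(P_*)\le-2\pi\Lambda\log\bar R+C .
\end{equation}

The next proposition shows that a path with comparable energy cannot approach the boundary of a suitable box of parameters.

\begin{proposition}[Confinement of paths]\label{confinement}
For every $C_0$ there are $L>1$ and $\beta_0<\beta_*$ such that the following holds for $\beta_0<\beta<\beta_*$.
Let $P$ be a path with $\cF(P)\le-2\pi\Lambda\log\bar R+C_0$ and
\begin{equation}\label{outer}
|c|+|b|\le C_1,\qquad\pm c(\pm1)-|b(\pm1)|\ge c_1,\qquad\frac{\bar R}{2L}\le R\le2L\bar R .
\end{equation}
Then $|R-R(0)|+|p-p(0)|\le L$, and
\begin{equation}\label{inner}
|c|+|b|\le C_1-1,\qquad\pm c(\pm1)-|b(\pm1)|\ge c_1+1,\qquad\frac{\bar R}{L}\le R\le L\bar R .
\end{equation}
\end{proposition}
\begin{proof}
The constants $C$ below do not depend on $L$, provided that $\bar R$ is large in terms of $L$ and $C_0$.
By Lemma~\ref{rings},
\[
C_0\ge\cF(P)\ge C^{-1}(\min R)\int_{-1}^1|\dot P|^2-C\max R .
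\]
This first gives $\int|\dot P|^2\le CL^2$, and hence $\max R\le2\min R$.
Using the same inequality again, we get $\int|\dot P|^2\le C$.
So $|R-R_0|+|p-p(0)|\le C$, where $R_0=R(0)$.

We may now replace $R$ by $R_0$ in Lemma~\ref{rings}, at a bounded cost. Since $|\xi_\theta|\ge|\dot c_\theta|$,
\[
\cF(P)\ge\frac{\pi^2R_0}2\fint T_\beta(c_\theta)-2\pi\Lambda\log R_0-C .
\]
With $x=R_0/\bar R$, it follows that
\[
2\pi\Lambda(x-\log x)+\frac{\pi^2R_0}2\fint\big(T_\beta(c_\theta)-\gamma(\beta)\big)\le C+C_0 .
\]
Each $c_\theta$ is admissible by \eqref{outer}, so the last integrand is nonnegative.
Thus $x$ and $1/x$ are bounded in terms of $C+C_0$.
We fix $L$ large enough for the assertions about $R$ and $p$.

The set of $\theta$ with $T_\beta(c_\theta)>\gamma(\beta)+\delta_1$ has measure $O(1/\bar R)$.
For all other $\theta$, the function $c_\theta$ satisfies \eqref{margin}.
Since $|\partial_\theta c_\theta|\le C_1$, for large $\bar R$ every $c_\theta$ satisfies $|c_\theta|\le C_1-1$ and $\pm c_\theta(\pm1)\ge c_1+1$.
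Taking extrema over $\theta$ gives \eqref{inner}.
\end{proof}

\section{A calibration for the tails}\label{sec:calibration}

We now define the class in which $F_\eps$ will be minimized. Given $L>1$ and $\beta$ close to $\beta_*$, let
\begin{align*}
\cK&=\{u\in\cM:\ \lambda=0,\ |c|+|b|\le C_1-1,\ \bar R/L\le R\le L\bar R,\ |p|\le L\},\\
\cK^\pm&=\{u\in\cK:\ \pm c-|b|\ge c_1+1\}.
\end{align*}
These sets are compact. Let $\delta\le1/4$ and $\tau_*$ be as in Lemma~\ref{covering}.
By Lemma~\ref{classification} we can decrease $\delta$ so that the following also holds.
Every map in $\cM\cup\{e_3\}$ within distance $\delta$ of $\cK$ lies in $\cM$ and satisfies
\begin{equation}\label{box}
|\lambda|\le\tfrac12,\qquad|c|+|b|\le C_1,\qquad\frac{\bar R}{2L}\le R\le2L\bar R,\qquad|p|\le2L .
\end{equation}
If it is within distance $\delta$ of $\cK^\pm$, it also satisfies $\pm c-|b|\ge c_1$.
One more smallness condition on $\delta$, depending only on $\alpha$, $\eta$ and $k$, appears in Lemma~\ref{existence}.

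For $f\in H^1(\Sigma)$, the slices $f(\zeta)$ are defined for all $\zeta\in[-1,1]$, and the trace inequality gives
\begin{equation}\label{trace}
\|f\|_*:=\sup_{|\zeta|\le1}\|f(\zeta)\|_{L^4(\R^2)}\le C\|f\|_{H^1(\Sigma)} .
\end{equation}
A map $u\colon\Sigma\to\Sp$ with $u-e_3\in H^1(\Sigma)$ is called \emph{centered} if
\begin{equation}\label{constraint}
\dist(u(\zeta),\cK)\le\delta\quad\text{for all }\zeta,\qquad\dist(u(\pm1),\cK^\pm)\le\delta .
\end{equation}
Let $\cC$ be the set of horizontal translates of centered maps.
On $\cC$ we have $Z(u(\zeta))\le C'$ for all $\zeta$, and $W(u(\zeta))\ge0$ for almost all $\zeta$.

\begin{lemma}[Upper bound]\label{upper}
There is $C_2$, independent of $L$ and $\beta$, such that for small $\eps$
\[
\inf_\cC F_\eps\le\pi\Lambda\log\frac1{\eps^2}-2\pi\Lambda\log\bar R+C_2 .
\]
\end{lemma}
\begin{proof}
Take the slices of $P_*$ and replace $w=1/v$ by $w_\eps=\chi(\eps|z|)w$.
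Here $\chi$ is a fixed cutoff with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
For small $\eps$ the new map belongs to $\cC$, and its slices have degree zero.

We have $\partial_{\bar z}w=-w^2$, and $|w|\le2\eps$ for $|z|\ge1/\eps$.
So $|B|\le4|\partial_{\bar z}w_\eps+w_\eps^2|\le C\eps^2$, and $B$ is supported in $1\le\eps|z|\le2$.
Hence $W\le C\eps^2$ on each slice.
On each slice, $\int\omega\le M+2\pi\log(2/\eps)+o(1)$.
The terms $\int|\dot u|^2$ and $Z$ converge to their values for $P_*$. Now use \eqref{testpath}.
\end{proof}

For the lower bound, we split $\omega=\min(\omega,\tau)+(\omega-\tau)_+$ and calibrate the first part.
What remains of the energy is
\[
F^\tau(u)=\int_\Sigma\Big(\frac14\big(1-\tfrac12\mathbf 1_{\{\omega<\tau\}}\big)|\dot u|^2+\alpha(\omega-\tau)_+-\beta\omega^2\Big)
+k\int_{\partial\Sigma}\big((\omega-\tau)_+-\omega^2\big).
\]

\begin{proposition}[Calibration]\label{calibration}
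There is $C_3$, depending only on $\alpha$ and $k$, such that for small $\eps$, all $u\in\cC$, and all $\tau\in[\eps^2,\tau_*]$,
\begin{equation}\label{lower}
F_\eps(u)\ge\pi\Lambda\log\frac\tau{\eps^2}-C_3+\frac1{4\eps^2}\int_{-1}^1W(u(\zeta))\dd\zeta+F^\tau(u).
\end{equation}
\end{proposition}
\begin{proof}
Put $\omega_\tau=\min(\omega,\tau)$. We must show that
\[
I:=\frac1{4\eps^2}\int_{-1}^1W\dd\zeta+\int_\Sigma\Big(\frac18\mathbf 1_{\{\omega<\tau\}}|\dot u|^2+\alpha\omega_\tau\Big)+k\int_{\partial\Sigma}\omega_\tau
\ \ge\ \pi\Lambda\log\frac\tau{\eps^2}-C_3 .
\]

\emph{Spreading the surface term.}
Let $d=1-|\zeta|$ be the distance to $\partial\Sigma$. For $s\ge0$ define
\[
\nu(s)=(s/\eps^2)^{1/4},\qquad\psi(d,s)=s\,e^{-d(2k+\nu(s))}.
\]
Then $\partial_d\psi=-(2k+\nu)\psi$ and $\partial_s\psi=e^{-d(2k+\nu)}(1-d\nu/4)$.
Since $|1-x/4|\le e^{x/2}$ for $x\ge0$, we have $s|\partial_s\psi|^2\le\psi$.
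Also $\dot\omega^2\le\omega|\dot u|^2$. At $s=\omega_\tau$, Young's inequality therefore gives
\[
k|\partial_s\psi|\,|\dot\omega_\tau|\le\frac18\mathbf 1_{\{\omega<\tau\}}|\dot u|^2+2k^2\psi .
\]
Integrate the derivative of $k\psi(d,\omega_\tau)$ along vertical segments from each surface to the midplane, where $\psi\ge0$.
The terms $2k^2\psi$ cancel, and we obtain
\[
k\int_{\partial\Sigma}\omega_\tau+\frac18\int_\Sigma\mathbf 1_{\{\omega<\tau\}}|\dot u|^2\ge\int_\Sigma k\,\nu(\omega_\tau)\,\psi(d,\omega_\tau).
\]
Consequently
\begin{equation}\label{spread}
I\ge\int_{-1}^1\Big(\frac{W(u(\zeta))}{4\eps^2}+\int_{\{\omega<\tau\}}\mu(\zeta,\omega)\,\omega\Big)\dd\zeta,
\qquad\mu(\zeta,s)=\alpha+k\nu e^{-d(2k+\nu)} .
\end{equation}

\emph{The estimate on one slice.}
We claim that, for almost every $\zeta$, the expression in parentheses is at least
\begin{equation}\label{slice}
\pi\int_{\eps^2}^\tau\frac{\mu(\zeta,s)}{s+\frac12\eps^2\mu(\zeta,s)}\dd s .
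\end{equation}
This quantity is at most $C\eps^{-1/2}$, since $\mu\le\alpha+k\nu$.
So the claim holds for small $\eps$ in case (a) of Lemma~\ref{covering}.

In case (b), $W=\frac12\int|B|^2$. Pointwise, we have
\[
4j_-\le|\nabla u|^2-2j=|\partial_1u+u\times\partial_2u|^2\le(|B|+4\omega)^2
\le\Big(\frac{|B|^2}{8\eps^2}+\mu\omega\Big)\Big(8\eps^2+\frac{16\omega}\mu\Big),
\]
where the last step is the Cauchy--Schwarz inequality. That is,
\begin{equation}\label{pointwise}
\frac{|B|^2}{8\eps^2}+\mu\omega\ge\frac{\mu}{4\omega+2\eps^2\mu}\,j_- .
\end{equation}
Integrate \eqref{pointwise} over $\{\eps^2<\omega<\tau\}$ and apply Lemma~\ref{covering}(b),
approximating the weight from below by functions in $C_c(\eps^2,\tau)$. This proves the claim.

\emph{Integration over the slices.}
For $s\ge\eps^2$ we have $\nu\ge1$, and
\[
\int_{-1}^1\mu\dd\zeta=2\alpha+\frac{2k\nu}{2k+\nu}\big(1-e^{-2k-\nu}\big)\ge\Lambda-\frac C\nu,
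\qquad
\frac{\eps^2\mu}s\le\frac{\alpha+k\nu}{\nu^4}\le\frac C\nu .
\]
Thus \eqref{spread} and \eqref{slice} give $I\ge\pi\int_{\eps^2}^\tau(\Lambda-C/\nu)\,s^{-1}\dd s$.
Since $\int_{\eps^2}^\infty(s\nu)^{-1}\dd s=4$, the proof is complete.
\end{proof}

From now on we set $C_0=C_2+C_3+\pi\Lambda+1$.
We take $L$ and $\beta_0$ from Proposition~\ref{confinement}, and we fix $\beta\in(\beta_0,\beta_*)$.

\section{The constrained problem and its limit}\label{sec:limit}

We begin with a compactness observation.
Let $u_n$ be centered maps with $\nabla u_n$ bounded in $L^2(\Sigma)$. Then
\begin{equation}\label{equicontinuity}
\|u_n(\zeta)-u_n(\zeta')\|_4^4\le4\|u_n(\zeta)-u_n(\zeta')\|_2^2\le C'|\zeta-\zeta'| .
\end{equation}
So a subsequence converges to a map $u$ in $C([-1,1];L^2_{\rm loc})$, and almost everywhere in $\Sigma$ and on $\partial\Sigma$.
For fixed $\zeta$, the points of $\cK$ nearest to $u_n(\zeta)$ have strongly convergent subsequences, and the same holds for $\cK^\pm$.
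By Fatou's lemma, $u$ satisfies \eqref{constraint}. Together with \eqref{equicontinuity}, this also gives
\begin{equation}\label{twodelta}
\limsup\|u_n-u\|_*\le2\delta\le\tfrac12 .
\end{equation}

\begin{lemma}[Existence]\label{existence}
If $\delta$ is small, then $F_\eps$ attains its infimum on $\cC$ for all small $\eps$.
\end{lemma}
\begin{proof}
With $f=u-e_3$, write $F_\eps=(\frac1{2\eps^2}-1)\int_{-1}^1W\dd\zeta+\mathcal Q(f)+\mathcal N(f)$, where
\begin{align*}
\mathcal Q(f)&=\int_\Sigma\Big(\frac12|\nabla'f|^2+\frac14|\dot f|^2+\frac\alpha4|f|^2\Big)+\frac k4\int_{\partial\Sigma}|f|^2,\\
\mathcal N(f)&=\int_\Sigma\Big(-2|f|^2\,\nabla'\cdot f'+\frac{8-\beta}{16}|f|^4\Big)-\frac k{16}\int_{\partial\Sigma}|f|^4 .
\end{align*}
Since $k>0$, we have $\mathcal Q(f)\ge C^{-1}\|f\|_{H^1}^2$. On $\cC$, moreover, $\mathcal N\ge-\frac12\mathcal Q-C'$.
So a centered minimizing sequence $u_n$ is bounded in $e_3+H^1$.
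It has a centered limit $u$ as above.

By Lemma~\ref{semicontinuity} and Fatou's lemma, $\liminf\int W(u_n)\dd\zeta\ge\int W(u)\dd\zeta$.
Put $f_n=u_n-u$. We split the cubic term as in Lemma~\ref{semicontinuity}, and the quartic terms by the Brezis--Lieb lemma~\cite{BL83}. This gives
\[
F_\eps(u_n)\ge F_\eps(u)+\mathcal Q(f_n)+\mathcal N(f_n)-o(1).
\]
By \eqref{trace}, $|\mathcal N(f_n)|\le C(\|f_n\|_*+\|f_n\|_*^2)\,\mathcal Q(f_n)$.
By \eqref{twodelta}, the right side is at most $\frac12\mathcal Q(f_n)$ for small $\delta$ and large $n$. So $u$ is a minimizer.
\end{proof}

\begin{proposition}[Convergence to a path]\label{convergence}
Let $\eps_n\to0$, and let $u_n$ be centered maps with $F_{\eps_n}(u_n)\le\min_\cC F_{\eps_n}+1$. Then
\begin{equation}\label{apriori}
\frac1{\eps_n^2}\int_{-1}^1W(u_n(\zeta))\dd\zeta+\int_\Sigma|\dot u_n|^2\le C' .
\end{equation}
Along a subsequence, $\|u_n-u\|_*\to0$, where $u$ is given by a path that satisfies the conclusions of Proposition~\ref{confinement}.
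\end{proposition}
\begin{proof}
\emph{Bounds.}
Write $\omega_n=\omega(u_n)$. By Lemma~\ref{upper} and Proposition~\ref{calibration}, for $\eps_n^2\le\tau\le\tau_*$,
\begin{equation}\label{matched}
\frac1{4\eps_n^2}\int_{-1}^1W(u_n)\dd\zeta+F^\tau(u_n)\le\pi\Lambda\log\frac1\tau-2\pi\Lambda\log\bar R+C_2+C_3+1 .
\end{equation}
Since $Z$ is bounded on all slices, the choice $\tau=\tau_*$ gives \eqref{apriori}. We also obtain
\begin{equation}\label{mass}
\alpha\int_\Sigma(\omega_n-\tau)_++k\int_{\partial\Sigma}(\omega_n-\tau)_+\le\pi\Lambda\log\frac1\tau+C'
\qquad(0<\tau\le\tau_*).
\end{equation}
For $\tau<\eps_n^2$, this follows directly from \eqref{Feps} and Lemma~\ref{upper}.

\emph{The limit is a path.}
By \eqref{coercive} and \eqref{apriori}, $\nabla u_n$ is bounded in $L^2(\Sigma)$.
Let $u$ be a limit as at the start of this section.
We may assume that $W(u_n(\zeta))\to0$ for almost every $\zeta$.
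For such $\zeta$, Lemma~\ref{semicontinuity} gives $W(u(\zeta))\le0$, and Lemma~\ref{covering} then gives $Q(u(\zeta))=W(u(\zeta))=0$.
By Lemma~\ref{classification} and the choice of $\delta$, the slice $u(\zeta)$ lies in $\cM$ and satisfies \eqref{box}.
The set \eqref{box} is compact, so by continuity this holds for all $\zeta$, and the parameters are continuous in $\zeta$.

Differences of slices are in $L^2$, so $\lambda$ is constant.
Fatou's lemma in \eqref{mass}, combined with \eqref{truncated}, gives
\[
\frac{\pi\Lambda}{1-|\lambda|^2}\log\frac1\tau\le\pi\Lambda\log\frac1\tau+C'
\]
for all small $\tau$. Hence $\lambda=0$.

Each $v-\bar z$ is now a M\"obius transformation, and it depends smoothly on its values at three points.
For almost every $z$, the function $u(z,\cdot)$ is in $H^1(-1,1)$.
So the parameters form a path $P$, and $P$ satisfies \eqref{outer}.

\emph{Nothing escapes to infinity.}
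The identity $\omega^{3/2}=\frac34\int_0^1\tau^{-1/2}(\omega-\tau)_+\dd\tau$ and \eqref{mass} show that $u_n(1)-e_3$ is bounded in $L^3(\R^2)$.
By \eqref{equicontinuity}, $f_n=u_n-u$ is bounded in $L^3(\Sigma)$.
Divide $\Sigma$ into unit cubes $V$. On each of them,
\[
\|f_n\|_{L^4(V)}^4\le C\|f_n\|_{L^3(V)}^2\big(\|\nabla f_n\|_{L^2(V)}^2+\|f_n\|_{L^3(V)}^2\big).
\]
Summing, we see that $f_n\to0$ in $L^4(\Sigma)$ if $\sup_V\|f_n\|_{L^3(V)}\to0$.

Suppose that this supremum does not tend to zero.
Then there are $|z_n|\to\infty$ such that, along a subsequence, $u_n(\cdot+z_n,\cdot)$ converges in $C([-1,1];L^2_{\rm loc})$ to a map $\tilde u\not\equiv e_3$.
For almost every $\zeta$, Lemma~\ref{covering} gives $Q(u_n(\zeta))=0$ for large $n$.
So $B(u_n(\zeta))\to0$ in $L^2$, and $B(\tilde u(\zeta))=0$.
By \eqref{splitting} and \eqref{twodelta}, $\limsup\frac12\|\nabla'f_n(\zeta)\|_2^2\le1$.
Hence $\frac12\|\nabla'\tilde u(\zeta)\|_2^2\le1<4\pi$, and $Q(\tilde u(\zeta))=0$.

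By Lemma~\ref{classification}, some slice of $\tilde u$ belongs to $\cM$, and so it is not in $e_3+L^2$.
Since differences of slices are in $L^2$, we get $\int\omega(\tilde u(1))=\infty$.
Now apply Fatou's lemma in \eqref{mass} near the origin and near $z_n$ at the same time.
By \eqref{truncated}, the first region already contributes $\pi\Lambda\log(1/\tau)-C'$. Therefore
\[
k\int\big(\omega(\tilde u(1))-\tau\big)_+\le C'\qquad\text{for all small }\tau,
\]
a contradiction. Thus $f_n\to0$ in $L^4(\Sigma)$, and \eqref{equicontinuity} improves this to $\|f_n\|_*\to0$.

\emph{The energy of the path.}
The terms of $F^\tau(u_n)$ that contain $\omega^2$ now converge.
The other terms are lower semicontinuous; for the first one, note that $\{\omega(u)=\tau\}$ is a null set.
By \eqref{truncated},
\[
\liminf_{n\to\infty}F^\tau(u_n)\ge F^\tau(u)=\cF(P)+\pi\Lambda\log\frac1\tau-\pi\Lambda+o(1)\qquad(\tau\to0).
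\]
With \eqref{matched}, this gives $\cF(P)\le-2\pi\Lambda\log\bar R+C_0$. So Proposition~\ref{confinement} applies.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We use the small-energy theorem of Schoen and Uhlenbeck in the following form;
see \cite[Lemma~2.3 and Theorem~3.1]{SU82} and~\cite{Luc88}.
There are $\eps_*,\vartheta>0$ with the following property.
Let $m\in H^1(B_r;\Sp)$, where $B_r\subset\R^3$ is a ball of radius $r$. Assume that
\begin{equation}\label{almost}
\int_{B_s}|\nabla m|^2\le(1+As)\int_{B_s}|\nabla\tilde m|^2+As^2
\end{equation}
for every ball $B_s\subset B_r$ and every $\tilde m\in H^1(B_s;\Sp)$ with the same trace as $m$.
If $Ar+r^{-1}\int_{B_r}|\nabla m|^2\le\eps_*$, then $|m(x)-m(y)|\le C(|x-y|/r)^\vartheta$ on $B_{r/2}$.

\begin{proof}[Proof of Theorem~\ref{main}]
For small $\eps$, let $u_\eps$ be a centered minimizer of $F_\eps$ on $\cC$, and let $m_\eps\in\mathcal A$ be the same map in the original variables.

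\emph{Stability.}
Let $u$ be a limit in Proposition~\ref{convergence}.
After a translation by $p(0)$, its slices lie in $\cK$ and its boundary slices lie in $\cK^\pm$.
So every sphere-valued map in $e_3+H^1(\Sigma)$ within $\|\cdot\|_*$-distance $\delta$ of $u$ belongs to $\cC$.
Arguing by contradiction along sequences, we obtain the following statement for small $\eps$.

\smallskip\noindent
$(\ast)$ \emph{If $u\in\cC$ and $F_\eps(u)\le\min_\cC F_\eps+1$, then every sphere-valued $\tilde u\in e_3+H^1(\Sigma)$ with $\|\tilde u-u\|_*\le\delta/2$ belongs to $\cC$.}

\smallskip\noindent
By \eqref{trace}, $u_\eps$ is therefore a local minimizer in $H^1$.
A continuous path in $H^1$ is uniformly continuous for $\|\cdot\|_*$.
If it starts at $u_\eps$ and satisfies $F_\eps\le F_\eps(u_\eps)+1$, then finitely many applications of $(\ast)$ show that it stays in $\cC$.
Since $E=2\eps F_\eps$, this proves (ii).
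The energy asymptotics in (iii) follow from Lemma~\ref{upper} and from \eqref{lower} with $\tau=\tau_*$.

\smallskip
For the other assertions, it suffices to prove them for large $n$ along a subsequence of any given sequence $\eps_n\to0$.
Write $u_n$ and $m_n$ for the minimizers, and let $u$ be their limit from Proposition~\ref{convergence}.

\emph{Almost minimality.}
Choose $r_0$ with $2(\pi r_0^2)^{1/4}\le\delta/2$.
By $(\ast)$, $m_n$ minimizes $E$ among all maps in $\mathcal A$ that differ from it only in a vertical cylinder of radius $r_0$.
Extend $m_n$ across both surfaces by even reflection.
A competitor $\tilde m$ in a ball $B_s$ with $s\le r_0$ gives one competitor in $\mathcal A$ for each side of the surface.
We add the corresponding energy inequalities.

The change of the surface term is an integral of $K_s\partial_3(m_{n,3}^2-\tilde m_3^2)$, up to sign.
So all terms other than exchange change by at most
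\[
C\int_{B_s}\big(1+|\nabla m_n|+|\nabla\tilde m|\big)\le Cs\int_{B_s}\big(|\nabla m_n|^2+|\nabla\tilde m|^2\big)+Cs^2 .
\]
After decreasing $r_0$, we obtain \eqref{almost} with $A$ independent of $n$.

\emph{Regularity.}
In the original variables, \eqref{apriori} reads
\[
\int_{-\ell}^\ell W(m_n(\cdot,x_3))\dd x_3+\int_\Omega|\partial_3m_n|^2\le C'\eps_n .
\]
Let $x^n\in\overline\Omega$ be arbitrary points, and pass to a subsequence with $\eps_nx_3^n\to\zeta$.
The slices of $m_n$ at heights within distance $1$ of $x_3^n$ converge uniformly in $L^4$ to $g=u(\zeta)$.
The slices of $u$ satisfy $|\nabla g|\le C'$. By \eqref{strong}, for every fixed $r\le r_0$,
\[
\limsup_{n\to\infty}\frac1r\int_{B_r(x^n)}|\nabla m_n|^2\le C'r^2 .
\]
Fix $r$ with $Ar+C'r^2<\eps_*$.
For large $n$, the small-energy theorem then applies in every ball of radius $r$ centered in $\overline\Omega$.
So the maps $m_n$ are H\"older continuous on $\overline\Omega$, uniformly in $n$.

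As continuous weak solutions of the Euler--Lagrange system, they are smooth in $\Omega$ by the usual bootstrap; see~\cite{SU82,Hel02}.
Since $m_n-e_3$ is uniformly continuous and square integrable, it tends to zero at infinity.
Finally, the uniform H\"older bound in $z$ and $\|u_n-u\|_*\to0$ imply that $u_n\to u$ uniformly on $\overline\Sigma$.

\emph{The Hopf invariant.}
By \eqref{modulus} and \eqref{inner}, the boundary slices of $u$ satisfy $|v|\ge c_1+1$.
Since $|u-e_3|=2(1+|v|^2)^{-1/2}$ and $c_1=2/\eta$, we get $|u_n-e_3|<\eta$ on $\partial\Sigma$ for large $n$.
Uniform convergence then gives $H(m_n)=H(u)$.

Join the path $P$ of $u$ to the path $(2\zeta,1,0,0)$ by linear interpolation.
The conditions $R>0$ and $\pm c(\pm1)-|b(\pm1)|\ge2$ are convex, and both paths satisfy them.
By \eqref{modulus}, $|v|\ge2$ on $\partial\Sigma$ throughout this homotopy, so the boundary values stay in the upper hemisphere.
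The final map is the restriction of the Hopf map \eqref{hopf} to $\Sigma$.
Outside $\Sigma$ the Hopf map has $|v|\ge2$, so it is itself an extension of the kind used to define $H$.
Hence $H(m_n)=\pm1$.
The reflection $x_3\mapsto-x_3$ preserves $E$ and reverses $H$, so we may take $H=1$. This proves (i).

\emph{The shape.}
For large $n$, the limit $u$ satisfies $|v|\le2$ wherever the third component of $u_n$ is nonpositive.
At such points, \eqref{modulus} gives
\[
\big||z-p|-\varrho\big|\le|t|\le2+C_1 .
\]
By Proposition~\ref{confinement}, these points lie within a bounded distance of the cylinder $|z-p(0)|=R(0)$, and $\bar R/L\le R(0)\le L\bar R$.
By Lemma~\ref{tension}, $\bar R$ is comparable to $(\beta_*-\beta)^{-1}$. This completes the proof of (iii).
\end{proof}

\end{document}
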